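\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\bo}{\mathrm{bo}}
\newcommand{\td}[1]{\widetilde{#1}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Line}{Line}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\colim}{colim}

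\title[On the periods of $v_n$-self maps]{On the periods of $v_n$-self maps and the growth of the stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the periodicity theorem of Hopkins and Smith holds, at every prime and height, with periods that grow only linearly in the length of the complex, for a fixed $p$-torsion exponent. Up to a constant, this is the best that $\BP$-homology permits. We draw three consequences: (1) a positive proportion of the divided $\beta$-family survives to the stable stems, (2) outside of the class $4$ mod $8$, the dimensions in which the sphere has a unique smooth structure have density zero, and (3) the average $p$-rank of the first $N$ stable stems grows faster than every power of $\log N$. The proof rests on a calculation of the universal obstruction to lifting a power of an element through a multiplicative filtration. This obstruction lives in a complex built from Brown--Gitler spectra, in which all cells but one cancel.
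\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Periodic families in the stable homotopy groups of spheres are produced by iterating $v_n$-self maps of finite complexes. Which families exist therefore depends on the periods of these maps.

At height $2$ and the prime $2$, the most successful tool for finding periods has been the $\tmf$-resolution. It yields $v_2^{32}$-self maps of $S/(2,v_1^4)$ and $S/(8,v_1^8)$ \cite{BHHM,BMQ}, and through them many exotic spheres. Behrens, Ormsby, Stapleton and Stojanoska \cite{BOSS} study $\tmf_*\tmf$ in order to make this resolution computable. Their model is Mahowald's determination of the $v_1$-periodic stable stems from the Brown--Gitler decomposition of $\bo\wedge\bo$ \cite{Mah81}.

At height $2$, such calculations have treated one Moore spectrum at a time. Algebra suggests a uniform answer: $v_2^{p^k}$ is invariant modulo $(p,v_1^j)$ for $j\le p^k$, so the period of $S/(p,v_1^j)$ ought to be proportional to $j$. The periodicity theorem \cite{HS} provides self maps, but no such bound. In this paper we prove that the algebraic prediction is correct up to a constant, at all primes and heights.

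Our results are the following.
\begin{enumerate}
\item Fix a finite complex $W$ of type at least $n$. A complex which is built from $\ell$ spectra of the form $W\wedge Y$, and is killed by $p^a$, has a $v_n$-self map whose period is at most a constant times $p^a\ell$ (Theorem~\ref{thm:linear}).
\item For suitable $a$ and $c$, the generalized Moore spectrum $S/(p^a,v_1^{i_1},\dots,v_n^{i_n})$ exists whenever each $i_j$ is divisible by $c\,p^{\lceil\log_p i_{j-1}\rceil}$, where $i_0=1$ (Theorem~\ref{thm:moore}).
\item There is a constant $c$ such that $\beta_{sp^k/j}$ is a permanent cycle for all $s\geq 1$ and $j\le p^{k-c}$, with $j\equiv0,3$ mod $4$ if $p=2$. Consequently, almost every sphere of dimension $\not\equiv4$ mod $8$ has an exotic smooth structure (Theorems~\ref{thm:beta} and~\ref{thm:exotic}).
\item For every $n\ge 2$ there is a $\gamma>0$ such that, for all large $N$,
$$\frac1N\sum_{t=1}^N\rank\pi_tS_{(p)}\ \ge\ \gamma\,(\log N)^{n-1}$$
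(Theorem~\ref{thm:growth}).
\end{enumerate}
We do not compute the constants, and we prove nothing about exotic spheres in dimensions $4$ mod $8$.

We use Brown--Gitler spectra, but no resolution by $\tmf$. Suppose that $x$ is an element of a filtered ring which is defined only modulo filtration $1$. The obstruction to lifting $x^N$ has a universal example whose layers are Brown--Gitler spectra. Truncated just above filtration $p^m$, this example turns out to be a single sphere. The obstruction is thus a number, and we show that it is divisible by $p^a$ when $p^{m+a}$ divides $N$.

Self maps of short period have a long history. For $p\ge5$, Oka \cite{Oka} used the Leibniz rule to double $j$ each time the period is multiplied by $p$. This realizes $\beta_{sp^k/j}$ for $j$ of order $2^k$, a vanishing proportion of the family found by Miller, Ravenel and Wilson \cite{MRW}. The Kervaire invariant theorems \cite{Rav78,HHR} show that some loss relative to algebra is unavoidable. Brown--Gitler spectra were first used to construct infinite families by Mahowald \cite{Mah77} and R.~Cohen \cite{RCohen}. Oka's elements show that the ranks of the stable stems are unbounded. That their \emph{average} is unbounded has been announced by Burklund, Carmeli, Hahn, Levy, Schlank and Yanovski, as a consequence of the failure of the telescope conjecture \cite{BHLS}. Much faster growth is conjectured in \cite{BurBig}. To our knowledge, (4) is new even for $n=2$. Finally, the method of controlling coherences by vanishing lines in a deformation of spectra is due to Burklund \cite{Bur}.

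\subsection{A tour of the paper}

\subsection*{Section 2} We compute the cohomology of a truncation of the cobar complex of the multiplicative formal group. This is the homology of our universal example.

\subsection*{Section 3} Section 3.1 constructs the universal example and proves the divisibility theorem for units. Section 3.2 removes the invertibility hypothesis, and Section 3.3 turns the result into a construction of self maps.

\subsection*{Section 4} We recall Burklund's deformation and study vanishing lines in it. The main point is that the intercept of a vanishing line can be read off from the positions of the cells.

\subsection*{Section 5} We combine Sections 3 and 4 to prove (1) and (2).

\subsection*{Section 6} We deduce (3) and (4).

\subsection{Notation and conventions}
We work $p$-locally, except when discussing smooth structures. The rank of a finitely generated $\ZZ_{(p)}$-module is its minimal number of generators. It does not increase on passing to subquotients, and is subadditive in exact sequences. We write $DX$ for the dual of $X$, and $\End(X)=DX\wedge X$. Given a map $I\to\one$ to the unit of a symmetric monoidal stable $\infty$-category, $\one/I^k$ is the cofiber of $I^k=I^{\wedge k}\to\one$.

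A filtered object $X$ is a tower $F^0X\leftarrow F^1X\leftarrow\cdots$, with layers $\gr^jX$ and boundary map $\partial\colon\gr^0X\to\Sigma F^1X$. We call $j$ the \emph{weight}. Smash products are formed by Day convolution. We say that $X$ is \emph{truncated at $r$} if $F^rX=0$. Truncation $X\mapsto X/F^r$ is a symmetric monoidal localization. On truncated objects, $\gr$ is conservative and preserves limits and colimits.

We use the following results of \cite{HS}; see also \cite[\S4]{HSt}. Any finite complex of type $n$ generates the thick subcategory of complexes of type $\ge n$. Every such complex has a $v_n$-self map inducing multiplication by $v_n^q$ on $\BP$-homology, with $q$ a power of $p$. Any two $v_n$-self maps have a common iterate. Likewise, a finite ring spectrum of type $\geq n$ has a $v_n$-element, and any two have a common power.

\section{Motivation: the multiplicative formal group}\label{sec:alg}

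\emph{Throughout Sections 2 and 3 we fix $m\ge0$ and put $r=p^m+1$.}

If $p^{m+a}$ divides $N$, then $p^a$ divides $\binom Nj$ for $1\le j\le p^m$. In other words,
\begin{equation}\label{eq:binom}
(1+z)^N\equiv1\mod(p^a,z^r).
\end{equation}
This congruence is the source of linear periods in algebra. We need a cochain-level form of it.

Give $\ZZ_{(p)}[z]$ the coproduct for which $t=1+z$ is grouplike, and give $z$ weight $1$. Let $\cB$ be its cobar construction, truncated at $r$. This is a filtered cosimplicial commutative ring, given in degree $s$ by the polynomials in $z_1,\dots,z_s$ modulo monomials of degree $\ge r$. Let $\cB(N)$ be the cobar construction with coefficients in the rank one comodule defined by $t^N$, and let $e\in\gr^0\cB(N)$ be its generator. We use the same names for the totalizations. Thus $\cB$ is a filtered $\EE_\infty$-ring and $\gr\cB(N)$ is free over $\gr\cB$ on $e$. The natural map $\cB(1)^{\otimes N}\to\cB(N)$ is an equivalence, since it is one on $\gr$. (Compare the filtered circle of \cite{MRT}.)

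In $\gr\cB$ the element $z$ is primitive. Hence in weights $<r$ the mod $p$ cohomology of $\gr\cB$ is
\begin{equation}\label{eq:cobar}
E[h_0,h_1,\dots]\otimes\FF_p[b_0,b_1,\dots]\quad(p\text{ odd}),\qquad\FF_2[h_0,h_1,\dots]\quad(p=2).
\end{equation}
Here $h_i=[z^{p^i}]$ has weight $p^i$, and $b_i=\pm\beta h_{i+1}$ has weight $p^{i+1}$; for $p=2$ we have $b_i=h_i^2$. Moreover $P^0h_i=h_{i+1}$. See \cite[\S3.1 and A1.5]{Rav86}.

\begin{prop}\label{prop:alg}
Let $a\ge1$, and suppose that $p^{m+a}$ divides $N$.
\begin{enumerate}
\item The mod $p$ cohomology of $F^1\cB(N)$ is one-dimensional, and lies in degree $1$.
\item The class $\partial e\in H^1(F^1\cB(N))$ is divisible by $p^a$.
\end{enumerate}
\end{prop}

\begin{proof}
The class $\partial e$ is represented by $\pm(t^N-1)$. By \eqref{eq:binom} this is $p^a$ times a cochain, which is a cocycle because the complex is torsion-free. This proves (2).

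Modulo $p$, the same congruence identifies $\cB(N)$ with $\cB$. Consider the multiplicative weight spectral sequence of the untruncated cobar complex mod $p$, which begins with \eqref{eq:cobar}. Let $\lambda=\sum_{j<p}(-1)^{j-1}z^j/j$. Since $\log t$ is primitive, the coboundary of $\lambda$ begins in weight $p$ with $\pm d(z^p)/p$, which represents $\pm b_0$. The Frobenius is a chain map which multiplies weights by $p$. Applying it repeatedly shows that $h_i$ survives until it hits $\pm b_i$, and that each $b_i$ is represented by a cocycle.

These differentials determine the spectral sequence. All monomials other than $1$ cancel in pairs
$$h_ib_i^kM\longmapsto\pm b_i^{k+1}M,$$
where $M$ involves only indices greater than $i$. The source has weight congruent to $p^i$ mod $p^{i+1}$, and the weight of the target is the next multiple of $p^{i+1}$. Suppose that the source has weight at most $p^m$. If $i<m$, then so does the target. If $i\ge m$, then the source is $h_m$. Thus $h_m$ is the only class of positive weight which survives in the truncation.
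\end{proof}

\section{Brown--Gitler spectra and the universal obstruction}

\subsection{The universal line bundle}

\emph{In Sections 3.1 and 3.2, all filtered spectra are truncated at $r$.}

Let $R$ be a filtered $\EE_2$-ring. Define $\Line(R)$ to be the space of pairs $(L,e)$, where $L$ is a filtered left $R$-module and $e\colon S\to\gr^0L$ is a basis of $\gr L$ over $\gr R$. Left $R$-modules form a monoidal $\infty$-category, and base change along $\EE_2$-maps is monoidal. So a pair has tensor powers $(L^N,e^N)$, which are natural in $R$.

\begin{prop}\label{prop:U}
The functor $\Line$ is corepresented by a filtered $\EE_2$-ring $U$. If $(L,e)$ is the universal pair, then $\gr U$ is the truncation of the free $\EE_2$-algebra on the class $y\in\pi_{-1}\gr^1U$ determined by $\partial e$.
\end{prop}

\begin{proof}
Suppose $R=\lim R_\alpha$. Given compatible pairs $(L_\alpha,e_\alpha)$, the module $L=\lim L_\alpha$ has $\gr L=\lim\gr R_\alpha=\gr R$. This construction is inverse to base change, as one checks on $\gr$. So $\Line$ preserves limits. It is accessible, and hence corepresentable.

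If $F^1R=0$, then $\Line(R)$ is contractible. Therefore $\gr^0U=S$. Next let $M$ be a filtered spectrum with $\gr^0M=0$. The trivial square-zero extension $S\oplus M$ is the pullback $S\times_{S\oplus\Sigma M}S$. Thus $\Line(S\oplus M)$ is the space of automorphisms of the trivial pair over $S\oplus\Sigma M$, which is $\Omega^\infty\Sigma F^1M$. Up to sign, this identification sends $(L,e)$ to $\partial e$.

It follows that the $\EE_2$-indecomposables of $U$ consist of a single cell $S^{-1}$ in weight $1$. Taking indecomposables commutes with $\gr$. So the map from the free algebra on $y$ to $\gr U$ is an equivalence on indecomposables, and is therefore an equivalence by induction on the weight.
\end{proof}

The layers $\gr^jU$ are thus finite spectra. They are shifts of the summands of $\Sigma^\infty\Omega^2S^3$, and so are Brown--Gitler spectra \cite{BP,RCohen}. We only need their homology.

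\begin{thm}\label{thm:unit}
Let $R$ be a filtered $\EE_2$-ring truncated at $p^m+1$, and let $x\in\pi_0\gr^0R$ be a unit. If $a\geq1$ and $p^{m+a}$ divides $N$, then $\partial(x^N)\in\pi_{-1}F^1R$ is divisible by $p^a$.
\end{thm}

\begin{proof}
The pair $(R,x)$ is classified by a map $U\to R$, and its $N$th power is $(R,x^N)$. Hence $\partial(x^N)$ is the image of $\partial(e^N)\in\pi_{-1}F^1(L^N)$. It suffices to treat this universal class.

The pair $(\cB(1),e)$ gives an $\EE_2$-map $H\ZZ_{(p)}\wedge U\to\cB$ which sends $y$ to $\pm h_0$. By F.~Cohen's theorem \cite{CLM}, the mod $p$ homology of $\gr U$ is $E[\xi^iy]\otimes\FF_p[\beta\xi^{i+1}y]$ for $p$ odd, and $\FF_2[\xi^iy]$ for $p=2$, where $i\geq0$. In an $\EE_\infty$-algebra, the operation $\xi$ on a class of degree $-1$ is $P^0$, up to a unit. Comparing with \eqref{eq:cobar}, we see that the map is an equivalence. Therefore
$$H\ZZ_{(p)}\wedge L^N\simeq\cB(N).$$

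By Proposition~\ref{prop:alg}(1), the finite spectrum $F^1(L^N)$ is equivalent to $S^{-1}$. Its Hurewicz map is thus an isomorphism in degree $-1$, and Proposition~\ref{prop:alg}(2) finishes the proof.
\end{proof}

\subsection{Removing the denominators}

Let $T$ be the filtered spectrum with $F^1T=S^{-1}$ and all other stages zero. It corepresents $\gr^0$, and $\gr T$ has a cell $x$ of degree $0$ and weight $0$, and a cell $y$ of degree $-1$ and weight $1$. The free $\EE_2$-algebra on $T$ is graded by length:
$$\cF=\bigoplus_N\cF_N,\qquad\cF_N=\big(\mathrm{Conf}_N(\RR^2)_+\wedge T^{\wedge N}\big)_{h\Sigma_N}/F^r.$$

\begin{prop}\label{prop:free}
If $a\ge2$ and $p^{m+a}$ divides $N>0$, then $\partial(x^N)\in\pi_{-1}F^1\cF_N$ is divisible by $p^a$.
\end{prop}

\begin{proof}
Let $\cF\to\cF'$ be the initial map of $\ZZ$-graded filtered $\EE_2$-rings which makes $x$ a unit in $\gr^0$. It exists because this condition is accessible and closed under limits.

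We claim that $\gr\cF'=(\gr\cF)[x^{-1}]$. Let $\iota$ be the right adjoint of $\gr$. For a ring $B$ graded by length and weight, $\gr(\iota B)$ is an extension of two shifts of $B$, as a module over itself. So $x$ is invertible in $\gr(\iota B)$ exactly when it is invertible in $B$. The two sides of the claim therefore have the same universal property.

By Theorem~\ref{thm:unit}, $\partial(x^N)$ is divisible by $p^a$ in $\pi_{-1}F^1\cF'_N$. We compare this group with $\pi_{-1}F^1\cF_N$ by homological stability. According to \cite{CLM}, the mod $p$ homology of $\gr\cF$ is free graded-commutative (polynomial if $p=2$). The generators are obtained from iterated Browder brackets in $x$ and $y$ by applying operations which multiply length and weight by $p$, and which send degree $\delta$ to $p\delta+p-1$ or $p\delta+p-2$. A bracket of length $s$ and weight $j$ has degree $s-1-j$, and $\xi x$ (which occurs only for $p=2$) has length $2$ and degree $1$. Thus every generator other than $x$ satisfies
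$$\text{degree}\ \ge\ (\text{length}-3\cdot\text{weight})/2.$$

Consequently the cofiber of $x\colon\gr^j\cF_{s-1}\to\gr^j\cF_s$ has no homotopy below degree $(s-3j)/2$. For $s>N\ge4p^m$ and $j\le p^m$, this number is at least $1$. So the cofiber of $F^1\cF_N\to F^1\cF'_N$ is $1$-connective, and the map is an isomorphism on $\pi_{-1}$.
\end{proof}

\subsection{From the universal example to self maps}\label{sec:Z}

We now work in a presentably symmetric monoidal stable $\infty$-category, with untruncated filtrations. Suppose given a map $I\to\one$, an invertible object $\LL$, and a map
$$x\colon\LL\to\one/I.$$
Let $P$ be the filtered object with $F^0P=\LL\times_{\one/I}\one$, $F^1P=I$ and $F^2P=0$. Then $\gr^0P=\LL$, and there are canonical maps $T\wedge\LL\to P$ and $F^0P\to\one$.

Fix $a\geq2$ and a positive multiple $N$ of $p^{m+a}$. Choose a finite free $\Sigma_N$-complex $E\simeq\mathrm{Conf}_N(\RR^2)$ with one orbit of vertices. We keep only a small part of the extended power of $P$: define $Z=Z(P)$ by
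$$F^iZ=\colim_{j\ge i,\ k\le j}\big(E^{(k)}_+\wedge F^j(P^{\wedge N})\big)_{h\Sigma_N},$$
where $E^{(k)}$ is the $k$-skeleton. Then $\gr^jZ=(E^{(j)}_+\wedge\gr^j(P^{\wedge N}))_{h\Sigma_N}$. In particular $\gr^0Z=\LL^N$, and
\begin{equation}\label{eq:Zcells}
\gr^jZ\text{ is built from finitely many objects }\Sigma^k\LL^{N-j}\wedge I^j\text{ with }0\le k\le j.
\end{equation}
There is a map $P^{\wedge N}\to Z$ which is the identity on $\gr^0$, and a map $F^0Z\to\one$ extending the $N$th power of $F^0P\to\one$. The construction commutes with exact symmetric monoidal functors.

The cells of $\cF_N$ which are missing from $Z(T)/F^r$ have dimension at least $1$. So Proposition~\ref{prop:free} also holds for $Z(T)/F^r$. Equivalently, the bottom cell of $\gr^0Z(T)\wedge S/p^a$ lifts to $(F^0Z(T)/F^r)\wedge S/p^a$.

Assume that $\LL$ is \emph{even}, by which we mean a smash product of images of even spheres under symmetric monoidal functors from finite spectra. The complex permutation bundle over $E/\Sigma_N$ is trivialized by the Vandermonde matrix, so the local system $\LL^{N}$ on $E/\Sigma_N$ is trivial. Hence $Z(T\wedge\LL)\simeq Z(T)\wedge\LL^N$, and our lift gives a map
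$$v\colon\LL^N\to(F^0Z/F^r)\wedge S/p^a.$$

Now let $X$ be an object with $p^a\cdot1_X=0$, and choose a retraction $S/p^a\wedge X\to X$. Suppose that $F^0Z\wedge X\to X$ extends to a map $\alpha\colon(F^0Z/F^r)\wedge X\to X$. We obtain a self map
\begin{equation}\label{eq:u}
u\colon\LL^N\wedge X\xrightarrow{\ \sigma\ }(F^0Z/F^r)\wedge X\xrightarrow{\ \alpha\ }X.
\end{equation}
Here $\sigma$ is $v\wedge1$ followed by the retraction. It is a section of the projection to $\gr^0Z\wedge X$.

\begin{lem}\label{lem:BP}
Suppose that we are in the category of spectra, that $\LL=S^d$, and that $x$ has Hurewicz image $w\cdot1\in\BP_d(S/I)$ for some $w\in\BP_d$. Then $u$ induces multiplication by $w^N$ on $\BP_*X$.
\end{lem}

\begin{proof}
Since $\BP$ is a multiplicative retract of $\MU$, we may work with $\MU$. The hypothesis gives a class $\td x\in\MU_d(F^0P)$ which lifts the generator of $\MU_d(S^d)$ and maps to $w\in\MU_d$. Equivalently, $T\wedge S^d\to\MU\wedge P$ factors through the filtered spectrum $S^d$ concentrated in weight $0$.

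As $\MU$ is an $\EE_\infty$-ring, $Z(T\wedge S^d)\to\MU\wedge Z(P)$ then factors through $Z(S^d)=S^{Nd}$. The Hurewicz image of $v$ is therefore the image of $\td x^N\in\MU_*(F^0Z)$. This class acts on $\MU\wedge X$ through its image $w^N$ in $\MU_*$, whatever the choice of $\alpha$.
\end{proof}

\section{Recollections on deformations, and vanishing lines}

To apply \eqref{eq:u} we must construct $\alpha$. We will do so in a category where the obstructions vanish for reasons of degree. \emph{In this section we fix $h\ge1$.}

\subsection{A tower of Moore spectra}

\begin{lem}\label{lem:tower}
There are maps of finite ring spectra $S=M_0\to M_1\to\cdots\to M_h=V$, and $v_n$-elements $x_n\in\pi_{d_n}M_n$ with $x_0$ a power of $p$, such that for all $n<h$:
\begin{enumerate}
\item $M_{n+1}=M_n/x_n$;
\item $d_n\ge4\dim M_n$;
\item the self map $x_n$ of $M_n$ is null after smashing with $V$.
\end{enumerate}
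\end{lem}

\begin{proof}
Burklund shows that if $R$ is an $\EE_k$-ring with $k\ge3$, and $x\in\pi_*R$ has even degree, then $R/x^{2k}$ is an $\EE_{k-1}$-$R$-algebra \cite{Bur}. Start with $k=h+3$ and apply this repeatedly. At each stage, first replace the $v_n$-element $x$ by a power which has large even degree and satisfies $x\wedge1=1\wedge x$ in $\pi_*(M_n\wedge M_n)$. Then $x_n\wedge1=1\wedge x_n=0$ in $\pi_*(M_n\wedge V)$, which gives (3).
\end{proof}

\subsection{The deformation}

We use the following form of Pstr\k{a}gowski's synthetic spectra \cite{Pst}. It is the category of additive sheaves of spectra on finite spectra, for the topology of maps which become split epimorphisms after smashing with $V$.

\begin{thm}[{\cite[Appendix A]{Bur}}]\label{thm:def}
There is a presentably symmetric monoidal stable $\infty$-category $\cD$, with symmetric monoidal functors $\nu$ from finite spectra to $\cD$ and $\rho$ from $\cD$ to spectra, such that:
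\begin{enumerate}
\item $\nu$ is fully faithful, $\rho$ preserves colimits, and $\rho\nu$ is the inclusion;
\item $\nu$ preserves those cofiber sequences which split after smashing with $V$;
\item $[\Sigma^{-s}\nu Y,\nu(V\wedge Y')]=0$ for $s>0$.
\end{enumerate}
\end{thm}

Put $S^{t,s}=\Sigma^{-s}\nu S^{t+s}$ and $\pi_{t,s}Y=[S^{t,s},Y]$. Thus $\rho S^{t,s}=S^t$, and suspension adds $(1,-1)$ to the bidegree. A \emph{finite object} is one built from finitely many cells $S^{t,s}$.

Let $J$ be the fiber of $S\to V$, a connective finite spectrum. For a finite spectrum $Y$ we have $\pi_{t,s}\nu Y=\pi_tY$ when $s\le0$, and there is a cofiber sequence
$$S^{0,1}\wedge\nu(J\wedge Y)\to\nu Y\to\nu(V\wedge Y).$$
By (3) and induction, $\pi_{t,s}\nu Y$ is a quotient of $\pi_t(J^s\wedge Y)$ for $s\ge0$. In particular, for $n\ge1$ the groups $\pi_{t,s}\nu M_n$ are finite, and vanish for $t<0$.

By Lemma~\ref{lem:tower}(3), there are cofiber sequences
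$$S^{d_n,1}\wedge\nu M_n\xrightarrow{\ \td x_n\ }\nu M_n\to\nu M_{n+1}$$
with $\rho(\td x_n)=\pm x_n$. So $\nu M_n$ is a finite object with cells in bidegrees $(t,0)$, where $0\le t\le\dim M_n$. Let $I_n$ be the fiber of $\one\to\nu M_n$.

\subsection{Intercepts}

Put $\mu_n=1/d_n$ for $1\le n<h$, and $\mu_h=0$. For a given $n$, the \emph{height} of a bidegree $(t,s)$ is $s-\mu_nt$. Suspension lowers heights by at most $2$. The cells of $\nu M_n$ have heights in $[-\frac14,0]$, and those of $I_n$ have height at least $\frac34$.

The \emph{intercept} of $Y$ is the supremum of the heights of its nonzero homotopy groups. We will use two facts constantly. If all cells of a finite object $A$ have height greater than the intercept of $Y$, then $[A,Y]=0$. If all cells of $A$ have height at most $b$, then smashing with $A$ raises intercepts by at most $b$.

Let $\cT_n$ be the class of finite objects whose intercept, with respect to $\mu_n$, is bounded above. It is closed under cofibers and under smashing with finite objects. It is closed under duals, because $DY$ is a retract of $DY\wedge Y\wedge DY$.

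\begin{lem}\label{lem:line}
Let $1\le n\le h$.
\begin{enumerate}
\item The intercept of $\nu M_n$ is at most $0$.
\item If $Y\in\cT_n$, then the groups $\pi_{t,s}Y$ are finite. If also $n<h$ and $Y\wedge\nu M_n\in\cT_{n+1}$, then $Y\in\cT_{n+1}$.
\item There is a constant $C$ with the following property. If $Y\in\cT_n$ has all its cells in heights $\le b$, then the intercept of $Y$ is at most $b+C$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $n=h$ this is Theorem~\ref{thm:def}(3). Suppose it is known for $n+1$. Since $\mu_{n+1}<\mu_n$ and nothing lives in negative stems, $\pi_{t,s}\nu M_{n+1}=0$ for $s>\mu_nt$. So every class of positive height in $\nu M_n$ is $\td x_n$ times another class of the same height. After finitely many divisions we reach a negative stem, so the class is zero.

(2) For large $k$, the map $I_n^k\to\End(Y)$ vanishes for reasons of height. Hence $Y$ is a retract of $Y\wedge\one/I_n^k$, which is built from the objects $Y\wedge\nu M_n\wedge I_n^j$. Both claims follow.

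(3) Heights form a discrete set, so if $Y$ has any nonzero homotopy, we may choose a nonzero class of maximal height. The cells of $I_n$ have positive height, so this class extends over $\nu M_n$. It therefore gives a nonzero class of the same height in $D\nu M_n\wedge Y$. We may take $C$ to be the intercept of $D\nu M_n$.
\end{proof}

\subsection{Qualitative periodicity}

Let $1\le n<h$. A \emph{periodicity map} of $Y\in\cT_n$ is a self map of bidegree $(kd_n,k)$, for some $k\ge1$, whose cofiber lies in $\cT_{n+1}$. Iterates of periodicity maps are periodicity maps, and $\td x_n$ is an example. The next lemma adapts arguments of \cite{HS}; similar statements for vanishing lines appear in \cite{Pal,Kra}.

\begin{lem}\label{lem:qual}
\leavevmode
\begin{enumerate}
\item If $f$ and $g$ are periodicity maps of $Y$ and $Y'$, then any map $\varphi\colon Y\to Y'$ commutes with suitable iterates of $f$ and $g$.
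\item Every object built from shifts of $\nu M_n$ by finitely many cofiber sequences has a periodicity map.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume $f$ and $g$ have the same bidegree $(kd_n,k)$. Let $A_i$ be the finite group $\pi_{ikd_n,ik}(DY\wedge Y')$. Composition with $f$ and with $g$ gives commuting maps $f^*,g_*\colon A_i\to A_{i+1}$. Their cofibers lie in $\cT_{n+1}$, and $\mu_{n+1}<\mu_n$, so both maps are isomorphisms for large $i$. Thus $f^*g_*^{-1}$ is an automorphism of the finite group $\colim_{g_*}A_i$. If $j$ is a large multiple of its order, then $\varphi f^j=g^j\varphi$.

(2) By (1), periodicity maps of $Y$ and $Y'$ have iterates which induce a self map of the cofiber of $\varphi$. The cofiber of that self map is built from two objects of $\cT_{n+1}$.
\end{proof}

\section{Self maps of linear period}

Here are the two main theorems. Their proofs share a preliminary construction, and occupy the rest of this section.

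\begin{thm}\label{thm:linear}
Let $n\geq1$, and let $W$ be a finite complex of type at least $n$. There is a constant $c$ with the following property. Let $X$ be a retract of a spectrum having a filtration with $\ell\geq1$ quotients, each of the form $W\wedge Y$ with $Y$ finite, and suppose that $p^a\cdot1_X=0$. If
$$p^k\ge p^{c+a}\,\ell,$$
then $X$ has a self map inducing multiplication by $v_n^{p^k}$ on $\BP_*X$.
\end{thm}

Given an integer $c$, call a sequence of positive integers $(i_1,\dots,i_n)$ \emph{admissible} if $c\,p^{\lceil\log_pi_{j-1}\rceil}$ divides $i_j$ for every $j$, where $i_0=1$.

\begin{thm}\label{thm:moore}
For each $n\geq1$ there are arbitrarily large integers $a$, and for each of these a constant $c$, with the following property. For every admissible sequence there is a finite spectrum $S/(p^a,v_1^{i_1},\dots,v_n^{i_n})$, obtained from $S$ by successively coning off self maps, whose $\BP$-homology is
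$$\BP_*/(p^a,v_1^{i_1},\dots,v_n^{i_n}).$$
\end{thm}

\begin{rmk}
Modulo $(p,\dots,v_{j-2})$ one has $\eta_R(v_j)=v_j+v_{j-1}t_1^{p^{j-1}}-v_{j-1}^pt_1$ for $j\geq2$. So the ideal above can be invariant only if $p^{\lceil\log_pi_{j-1}\rceil}$ divides $i_j$. Both theorems are therefore sharp up to the constants, for fixed $a$.
\end{rmk}

\subsection{The initial element}\label{sec:initial}

Fix $1\le n\le h$, and put $K=\one/I_n^7$. We choose an even object $\LL$ of height $0$ and a map $x\colon\LL\to K$, such that $\rho(x)$ has Hurewicz image $v_n^q\cdot1$ for some $q$.

Suppose first that $n=h$. Choose a self map of $\rho K$ inducing $v_n^q$, with $q$ a power of $p$, and restrict it along the unit to get a class in $\pi_d\rho K$. The layers of $K$ are $S^{0,j}\wedge\nu(V\wedge J^j)$, and on the $j$th layer $\rho\colon\pi_{t,s}\to\pi_t$ is bijective for $s\le j$. By the five lemma, $\rho$ is bijective on $\pi_{d,0}K$. So our class lifts to a map $x$ with source $\LL=S^{d,0}$.

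Now suppose that $n<h$. Since $\End(\nu M_n)$ has intercept at most $\frac14$, the unit extends to an action $\theta\colon K\wedge\nu M_n\to\nu M_n$. By Lemma~\ref{lem:qual}, $K$ has a periodicity map $g$, and $g\wedge1$ and $1\wedge\td x_n$ have a common iterate on $K\wedge\nu M_n$. By the K\"unneth formula for Morava $K$-theory, an iterate of $\rho(g)$ is then a $v_n$-self map. After replacing $g$ by an iterate, we may assume that
\begin{itemize}
\item $g$ has bidegree $(kd_n,k)$ with $k$ even,
\item $\rho(g)$ induces multiplication by $v_n^q$ on $\BP$-homology, and
\item $\theta\circ(g\wedge1)=\td x_n^k\circ\theta$.
\end{itemize}
Let $x$ be the restriction of $g$ along the unit, so that $\LL=S^{kd_n,k}$. The last condition says that $x$ maps to $\td x_n^k$ in $\End(\nu M_n)$.

In either case, apply Section~\ref{sec:Z} to $x$, with $I=I_n^7$. The cells of $I$ have height greater than $5$. So \eqref{eq:Zcells} gives, for $j\ge1$:
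\begin{equation}\label{eq:heights}
\text{the cells of $F^jZ$ have height $\ge3j$, and those of $\Sigma F^jZ$ have height $\ge3j-2$.}
\end{equation}
The same bounds hold for $F^j(P^{\wedge N})$. They are independent of $N$, $m$ and $a$.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Take $h=n$. The finite complexes $W$ for which some $J^k\wedge W\to W$ is null form a thick subcategory containing $V$. So there is such a $k=k_0$ for our $W$. These exponents add in cofiber sequences, so $J^{k_0\ell}\wedge X\to X$ is null. Let $m$ be least with $p^m\ge k_0\ell$.

The object $\one/I_n^{p^m}$ has intercept less than $p^m$. By \eqref{eq:heights}, the map $F^rZ\to\one$ therefore lifts to $I_n^{p^m}$. Applying $\rho$, we find that $F^r\rho Z\to S$ factors through $J^{p^m}$, and so is null after smashing with $X$. Thus the extension $\alpha$ exists.

Increasing $a$ by at most $2$, we may assume $a\geq2$. For each positive multiple $N$ of $p^{m+a}$, Lemma~\ref{lem:BP} shows that the map \eqref{eq:u} induces $v_n^{qN}$. Since $q$ is a power of $p$ and $p^m\le pk_0\ell$, the theorem follows.
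\end{proof}

\subsection{Iterating the construction}

The cofiber of such a self map has an evident filtration whose length is the product of $\ell$ and the period. For Theorem~\ref{thm:moore} we need a bound by their sum. We obtain it by staying in $\cD$.

\begin{prop}\label{prop:syn}
Let $n<h$ and $a\ge2$. Suppose that $Y\in\cT_n$ is killed by $p^a$, and that $\End(Y)$ has intercept at most $p^m$. For every positive multiple $N$ of $p^{m+a}$, there is a periodicity map $u\colon\LL^N\wedge Y\to Y$ such that $\rho(u)$ induces multiplication by $v_n^{qN}$ on $\BP$-homology.
\end{prop}

\begin{proof}
By \eqref{eq:heights}, $F^0Z\to\End(Y)$ extends to a map $\alpha\colon F^0Z/F^r\to\End(Y)$. Define $u$ by \eqref{eq:u}. Lemma~\ref{lem:BP} gives its effect on $\BP$-homology. It remains to show that its cofiber lies in $\cT_{n+1}$.

Since $\End(\nu M_n)$ has intercept at most $\frac14$, the map $F^0Z\to\End(\nu M_n)$ extends uniquely to a map $\alpha_0$ on $F^0Z/F^1=\LL^N$. The same is true with $P^{\wedge N}$ in place of $Z$, and there $\td x_n^{kN}$ is an extension. Hence $\alpha_0=\td x_n^{kN}$.

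Both $\alpha$ and $\alpha_0$ now give extensions of $F^0Z\to\End(Y\wedge\nu M_n)$ over $F^0Z/F^r$. The target has intercept at most $p^m+\frac14<3r-2$, so the two extensions agree. As $\sigma$ is a section, we conclude that
$$u\wedge1=1\wedge\td x_n^{kN}\quad\text{on }Y\wedge\nu M_n.$$
The cofiber of the right-hand side lies in $\cT_{n+1}$. By Lemma~\ref{lem:line}(2), so does the cofiber of $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moore}]
Take $h=n+1$. Let $X_1\in\cT_1$ be the cofiber of any power of $\td x_0$, so that $\rho X_1=S/p^a$ with $a$ as large as we please. By Lemma~\ref{lem:line}(2), $X_1$ is killed by some $p^{a'}$ with $a'\geq2$. We construct $X_{j+1}\in\cT_{j+1}$ as the cofiber of a periodicity map $u_j$ of $X_j$, such that $\rho(u_j)$ induces $v_j^{i_j}$.

Suppose that $X_j$ has been constructed. It is killed by $p^{2^{j-1}a'}$. For $1\leq l<j$, the map $u_l$ has bidegree $\kappa_l(d_l,1)$ with $\kappa_l=i_l|v_l|/d_l$. So the $2^j$ cells of $X_j$ have $\mu_j$-heights bounded in absolute value by a constant times $1+i_1+\dots+i_{j-1}$. Admissible sequences are nondecreasing, so Lemma~\ref{lem:line}(3) gives a constant $C$, independent of the sequence, such that
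\begin{equation}\label{eq:intercept}
X_j\text{ and }\End(X_j)\text{ have intercept at most }C\,i_{j-1}.
\end{equation}
Let $m=\lceil\log_pC\rceil+\lceil\log_pi_{j-1}\rceil$. Proposition~\ref{prop:syn} provides $u_j$ as soon as $i_j$ is divisible by $q\,p^{m+2^{j-1}a'}$. This holds for all admissible sequences if $c$ is sufficiently divisible. The required spectrum is $\rho X_{n+1}$.
\end{proof}

\section{Families in the stable stems}

\subsection{The divided $\beta$-family}

When the fraction $v_2^i/(pv_1^j)$ is invariant, let $\beta_{i/j}$ be its image under the double connecting homomorphism
\begin{equation}\label{eq:delta}
\Ext^0(\BP_*/(p^\infty,v_1^\infty))\to\Ext^2(\BP_*).
\end{equation}
It lies in stem $i|v_2|-j|v_1|-2$ of the Adams--Novikov spectral sequence.

\begin{thm}\label{thm:beta}
For each prime $p$ there is a constant $c$ such that the following hold for $1\le j\le p^{k-c}$.
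\begin{enumerate}
\item $S/(p,v_1^j)$ has a $v_2^{p^k}$-self map. Here $4$ must divide $j$ if $p=2$.
\item $\beta_{sp^k/j}$ is a permanent cycle for all $s\ge1$, provided that $j\equiv0,3$ mod $4$ if $p=2$.
\end{enumerate}
\end{thm}

\begin{proof}
Define $S/(p,v_1^j)$ using iterates of the Adams map. It is killed by $p^4$, and is built from at most $j$ shifts of $S/(p,v_1)$, or of $S/(2,v_1^4)$. So (1) follows from Theorem~\ref{thm:linear}.

Apply the $s$th iterate of the self map to the bottom cell, and project to the top cell. By the geometric boundary theorem \cite[2.3.4]{Rav86}, this realizes $\beta_{sp^k/j}$. If $p=2$ and $j\equiv3$ mod $4$, use $S/(2,v_1^{j+1})$ instead, and start from the class in $\pi_2S/2$ whose Hurewicz image is $v_1$.
\end{proof}

The complete family in \cite{MRW} has $j$ bounded by a constant times $p^k$. So Theorem~\ref{thm:beta} realizes a proportion of it which is bounded away from zero as $k$ grows.

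\subsection{Exotic spheres}

Let $\Theta_n$ be the group of homotopy $n$-spheres.

\begin{thm}\label{thm:exotic}
For every $R$, the group $\Theta_n$ requires at least $R$ generators for all $n\equiv0,2,6$ mod $8$ outside a set of density zero. In particular, the set of $n\not\equiv4$ mod $8$ for which $S^n$ has a unique smooth structure has density zero.
\end{thm}

\begin{proof}
Use $p=2$ for $n\equiv0,6$ mod $8$, and $p=3$ for $n\equiv2$ mod $8$. Write $n+2=|v_1|M$, so that $\beta_{i/j}$ lies in stem $n$ exactly when $M=(p+1)i-j$. With $c$ as in Theorem~\ref{thm:beta}, call $k\geq c+5$ a \emph{good scale} for $M$ if $-M$ is congruent mod $(p+1)p^k$ to some $j$ with
$$p^{k-c-1}<j\le p^{k-c}.$$
If $p=2$, then $j\equiv-M$ is congruent to $3$ or $0$ mod $4$. So each good scale gives a permanent cycle $\beta_{i/j}$ in stem $n$, and different scales give different values of $j$.

The interval above contains a complete set of residues mod $(p+1)p^{k-c-3}$. Within each such residue class, $k$ is therefore good for a proportion at least $p^{-c-3}$ of all $M$. On the other hand, whether $k$ is good depends only on $M$ mod $(p+1)p^k$. Let $k$ run through an arithmetic progression with difference $c+3$. Then each scale is good with probability at least $p^{-c-3}$, conditionally on all earlier ones. Hence almost every $M$ has at least $R+3$ good scales.

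The corresponding fractions are linearly independent. The kernel of \eqref{eq:delta} is the image of $\Ext^0(v_1^{-1}\BP_*/p^\infty)$, which is cyclic in each nonzero degree \cite[\S4]{MRW}. No differential can hit the $2$-line. So $\pi_nS$ has rank at least $R+2$. The image of $J$ is cyclic, and for even $n>4$ the group $\Theta_n$ has index at most $2$ in its cokernel \cite{KM}. This proves the first statement. For the second, recall that all odd spheres of dimension greater than $61$ have exotic smooth structures \cite{WX}.
\end{proof}

\subsection{The growth of the stable stems}

We do not need to know that any Greek letter element is nonzero in the sphere. Instead we detect many classes in a single complex with few cells.

\begin{thm}\label{thm:growth}
For every prime $p$ and every $n\ge2$ there is a $\gamma>0$ such that, for all large $N$,
$$\sum_{t=1}^N\rank\pi_tS_{(p)}\ \ge\ \gamma\,N(\log N)^{n-1}.$$
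\end{thm}

\begin{proof}
Fix $a$, $c$ and $X_1$ as in the proof of Theorem~\ref{thm:moore}. All constants below may depend on these choices, but not on the large integer $k$.

\emph{Step 1: one large complex.} Put $i'_1=cp^k$ and $i'_j=c\,p^{\lceil\log_pi'_{j-1}\rceil}$. These numbers lie between $p^k$ and a constant times $p^k$. Let $X'$ be the object $X_n$ built from this sequence. It is obtained from $X_1$ by attaching cells of $\mu_n$-height at least $\frac34\min_l\kappa_l-2n$, and this exceeds a positive constant times $p^k$.

Let $(i_1,\dots,i_n)$ be any admissible sequence with $i_n\le\varepsilon p^k$, and let $X=X_n$ be its associated object. If $\varepsilon<1$ is small enough, then \eqref{eq:intercept} shows that the inclusion $X_1\to X$ extends to a map $X'\to X$. Realize this map, compose with the $v_n^{i_n}$-self map of $\rho X$, and project to the top cell. We obtain a class
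$$y(i_1,\dots,i_n)\in\pi_t(D\rho X')\quad\text{with }t\le i_n|v_n|.$$

\emph{Step 2: independence.} Let $\mathfrak a=(p^a,v_1^{i_1},\dots,v_{n-1}^{i_{n-1}})$, and define $\mathfrak a'$ similarly. These ideals are generated by regular sequences of length $n$. So the universal coefficient spectral sequence gives, up to a shift,
$$\BP^*(\rho X)\cong\Ext^n_{\BP_*}(\BP_*/\mathfrak a,\BP_*)\cong\BP_*/\mathfrak a,$$
generated by the top cell, and similarly for $X'$. The first isomorphism is natural. Comparing Koszul complexes, we see that the Hurewicz image of $y(i_1,\dots,i_n)$ is a unit multiple of
$$v_1^{i_1'-i_1}\cdots v_{n-1}^{i'_{n-1}-i_{n-1}}v_n^{i_n}\in\BP_*/\mathfrak a'.$$
Distinct sequences give distinct members of the monomial basis of this free $\ZZ/p^a$-module.

The spectrum $D\rho X'$ has $2^n$ cells, whose dimensions are bounded in absolute value by a constant times $p^k$. So for some constant $C$,
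\begin{equation}\label{eq:count}
2^n\sum_{t=0}^{Cp^k}\rank\pi_tS\ \ge\ \#\{\text{admissible }(i_1,\dots,i_n):i_n\le\varepsilon p^k\}.
\end{equation}

\emph{Step 3: counting.} Let $A_j(k)$ be the number of admissible sequences of length $j$ with $i_j\le p^k$. Then $A_1(k)=\lfloor p^k/c\rfloor$. Choose $k_0$ with $p^{k_0}\ge c$. A sequence with $\lceil\log_pi_j\rceil=l_0\le k-k_0$ has at least
$$\frac{p^{k-l_0}}{2c}\ \ge\ \frac{p^k}{4c}\sum_{l\ge l_0}p^{-l}$$
admissible extensions with $i_{j+1}\le p^k$. Summing over sequences gives
$$A_{j+1}(k)\ \ge\ \frac{p^k}{4c}\sum_{l=0}^{k-k_0}p^{-l}A_j(l).$$
By induction, $A_n(k)$ is at least a positive constant times $p^kk^{n-1}$ for large $k$. The theorem now follows from \eqref{eq:count}.
\end{proof}

\end{document}
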